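\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal{M}_\kappa}
\DeclareMathOperator*{\E}{\mathbf{E}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Agnostic Learning of Halfspaces with Queries under Unknown
Well-Conditioned Marginals: Time $d^{\Theta(\eps^{-2/3})}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Agnostically learning a halfspace in $\R^d$ to excess error $\eps$ from random
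examples takes time about $d^{1/\eps^2}$, even for Gaussian inputs. If the
learner may query labels and the inputs are exactly Gaussian, the dependence on
$d$ drops to a fixed polynomial. It has been open how much of this gain survives
when the learner knows only that the input distribution is well behaved.

We answer this for unknown smooth, strongly log-concave marginals. We give a
query algorithm with running time $d^{O(\eps^{-2/3})}+2^{\poly(1/\eps)}$, and a
matching lower bound $d^{\Omega(\eps^{-2/3})}$ for statistical algorithms with
label queries. Under the subexponential hardness of Learning with Errors, no
algorithm at all runs in time $d^{\eps^{-\alpha}}$ with $\alpha<2/3$. The
algorithm uses a dimension reduction that needs no knowledge of the density and
takes the square root of the dimension in each round.
\end{abstract}

\tableofcontents

\section{Introduction}

Fitting a linear classifier to imperfect labels is one of the oldest tasks in
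machine learning. In the agnostic model \cite{kss94} the labels are arbitrary,
and the learner competes with the best classifier in a given class. A basic
question about this model is whether it helps to experiment, that is, to ask for
the labels of points of one's own choosing.

The problem we study is as follows. There are an unknown distribution $\mu$ on
$\R^d$, called the marginal, and an unknown measurable function
$y:\R^d\to\{\pm1\}$. The learner can draw points from $\mu$ and can query $y$
anywhere. With probability at least $0.9$ it must output a hypothesis
$H:\R^d\to\{\pm1\}$, to be evaluated without further queries, such that
\begin{equation}\label{eq:goal}
\Pr_{x\sim\mu}[H(x)\ne y(x)]\le
\inf_{f\in\mathcal C}\Pr_{x\sim\mu}[f(x)\ne y(x)]+\eps .
\end{equation}
Here $\mathcal C$ is the class $\mathcal C_1$ of halfspaces
$\sign(w\cdot x-b)$, or more generally the class $\mathcal C_m$ of Boolean
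functions of at most $m$ halfspaces.

For a constant $\kappa>1$, let $\M$ be the family of \emph{well-conditioned}
log-concave distributions. These have a density $p=e^{-V}$ with $V\in C^2$ and
\[
\kappa^{-1}I\preceq\nabla^2V\preceq\kappa I .
\]
We also require the mean to have norm at most $1$, which a learner can arrange
by subtracting an empirical mean. The learner is told only that $\mu\in\M$.

Without queries, polynomial regression solves the problem for halfspaces in time
$d^{\widetilde O(\eps^{-2})}$ \cite{kkms08,dgjsv10}. Statistical query
algorithms need $d^{\Omega(\eps^{-2})}$ already for the Gaussian \cite{dkpz21}.
Thus, for random examples, ignorance of the marginal costs almost nothing.

With queries, the two extreme cases are understood. Feldman \cite{fel09} proved
that queries do not help when the marginal is arbitrary. He, and also Gopalan,
Kalai and Klivans \cite{gkk08}, asked whether they help for halfspaces under
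specific marginals. Diakonikolas, Kane, Kontonis, Tzamos and Zarifis
\cite{dkktz24} showed that for the Gaussian they help a great deal.
Table~\ref{tab} summarizes these results.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Refs}&\textbf{Marginal}&\textbf{Queries}&\textbf{Running time}\\\hline
\cite{kkms08,dgjsv10,dkpz21}&unknown, in $\M$&no&$d^{\widetilde\Theta(\eps^{-2})}$\\\hline
\cite{fel09}&unknown, arbitrary&yes&no gain from queries\\\hline
\cite{dkktz24}&exactly Gaussian&yes&$\poly(d)\cdot2^{\poly(1/\eps)}$\\\hline
Ours&unknown, in $\M$&yes&$d^{\Theta(\eps^{-2/3})}$\\\hline
\end{tabular}
\caption{Halfspaces, for fixed $\eps$ and large $d$. The lower bounds in the
first and last rows are for statistical algorithms.}\label{tab}
\end{table}

The Gaussian algorithm relies on moving a point a long way without changing its
distribution. This requires knowing the marginal, whereas most of the theory of
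agnostic learning assumes only that the marginal lies in a family such as $\M$.
So we ask:
\begin{center}
\emph{How much do queries speed up agnostic learning when the marginal is well
behaved but unknown?}
\end{center}
To our knowledge, neither a speedup nor an obstruction was known.

\subsection{Our results}

Queries turn out to replace $\eps$ by $\eps^{1/3}$ in the exponent.

\begin{theorem}[Informal upper bound, see Theorem~\ref{thm:upper}]\label{thm:i1}
For fixed $\kappa$ and $m$, the class $\mathcal C_m$ is agnostically learnable
with queries under an unknown $\mu\in\M$ in time
$d^{O(\eps^{-2/3})}+2^{\poly(1/\eps)}$.
\end{theorem}

The algorithm is \emph{statistical}: it uses $\mu$ only to estimate
expectations, whose integrands may call the label oracle. Its exponent is
optimal among such algorithms.

\begin{theorem}[Informal statistical lower bound, see Theorem~\ref{thm:sq}]
\label{thm:i2}
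For every $\kappa>1$, every statistical algorithm with label queries that learns
halfspaces under $\M$ has complexity $d^{\Omega(\eps^{-2/3})}$.
\end{theorem}

\begin{theorem}[Informal cryptographic lower bound, see Corollary~\ref{cor:lwe}]
\label{thm:i3}
Assume that Learning with Errors (LWE) is subexponentially hard. Then for every
$\kappa>1$ and $\alpha<2/3$, no query algorithm learns halfspaces under $\M$ in
time $d^{\eps^{-\alpha}}$.
\end{theorem}

\begin{remark}
Both lower bounds allow improper hypotheses. The hard densities are everywhere
within a factor $1\pm O(\eps^{2/3})$ of the standard Gaussian density. The lower
bounds therefore also hold for the family of all log-concave marginals, and
for small multiplicative perturbations of the Gaussian.
\end{remark}

\paragraph{Preliminary discussion.}
Theorems~\ref{thm:i1} and~\ref{thm:i2} match, up to the constant in the
exponent, for every small $\eps\ge(\log d)^{-c}$. Theorem~\ref{thm:i3} covers
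all algorithms, but its instances have $\eps\le(\log d)^{-C}$. There the term
$2^{\poly(1/\eps)}$ dominates our upper bound, and we do not claim a tight
result. Our algorithm needs smoothness, so it does not cover uniform
distributions on convex bodies.

\subsection{Related works}

\subsubsection{Agnostic learning with a different guarantee}

If the optimal error in \eqref{eq:goal} may be multiplied by a constant or a
logarithmic factor, then halfspaces are learnable in polynomial time from
random examples under unknown log-concave marginals \cite{dkm26a,zhe26}. Such a
guarantee is empty when the optimal error is near $1/2$, as it is in our hard
instances.

\subsubsection{Prior works on learning with queries}

The closest algorithm is that of \cite{dkktz24}. It smooths the label function
and keeps the top eigenspace of its \emph{influence matrix}, the second moment
of the gradient. Each round of our dimension reduction uses this idea. Queries
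have also been used for constant-factor ReLU regression under the Gaussian
\cite{dkm26b}, and for recovering sums of ridge functions under small pointwise
noise \cite{liu25}.

The closest lower bound is due to Lange and Qiao \cite{lq26}. They show that
queries do not help in testable learning, and they also study statistical
algorithms with label queries. We use their device of filtering examples against
a random label function. In their setting, as in \cite{fel09}, the resulting
marginal need not be smooth or log-concave.

\subsection{Our techniques}

\subsubsection{Dimension reduction and filtering}

\paragraph{The obstacles.}
To differentiate $y$ we must average it over perturbations of a sample. The
perturbed point should again look like a sample, since labels elsewhere may be
misleading. Without knowing $\mu$, we can guarantee this only for noise of
variance about $d^{-1/2}$ per coordinate. Moreover, a direction in which $y$
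does not vary can still matter, because $\mu$ may correlate it with the other
directions.

\paragraph{Our approach.}
Noise of variance $d^{-1/2}$ leaves about $\sqrt d$ influential directions.
Inside their span, noise of variance about $d^{-1/4}$ is safe, and it leaves
about $d^{1/4}$ directions. After $\log\log d$ rounds the surviving subspace $W$
is small enough for exhaustive search.

Along $W^\perp$ the smoothed label is nearly constant. Its product with the
density is therefore, in effect, twice differentiable. Apply a low-pass filter
of width $h$ to a halfspace along $W^\perp$. The part removed has $L^1$ norm
$O(h)$, and two derivatives gain a further factor $h^2$. Its correlation with
the label is thus $O(h^3)$, and we can take $h\approx\eps^{1/3}$. The part kept
is close to a polynomial of degree $O(h^{-2})=O(\eps^{-2/3})$ in the variables of
$W^\perp$. Filtering followed by Taylor expansion is the FT-mollification method
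used in \cite{dkn10}. The extra factor $h^2$ is what queries contribute.

\subsubsection{Hiding a halfspace in the marginal}

\paragraph{The obstacles.}
Queries are useless if the label function is independent of the best halfspace.
The correlation must then be planted in the marginal, by multiplying the density
by a factor that follows the label. A completely random label function is too
rough for this to preserve log-concavity.

\paragraph{Our approach.}
We label by the sign of a random polynomial of degree $k$. It cannot be
predicted from $d^{ck}$ bits, yet it is stable under noise of variance $1/k$. We
couple its smoothed version to a hidden oscillation with $k$ vanishing moments.
Convexity allows a coupling of strength $1/k$, and the oscillation has
correlation $k^{-1/2}$ with a halfspace. This gives $\eps\approx k^{-3/2}$ again.

\section*{Roadmap}
Sections~\ref{sec:pre} and~\ref{sec:tools} fix notation and list standard tools.
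Section~\ref{sec:marg} proves three estimates for $\M$.
Section~\ref{sec:locate} gives the dimension reduction, Section~\ref{sec:weak}
the weak learner, and Section~\ref{sec:boost} the full algorithm.
Section~\ref{sec:lower} proves the lower bounds, and Section~\ref{sec:end} lists
open questions.

\section{Preliminaries}\label{sec:pre}

\subsection{Notations}

We fix $\kappa$ and $m$. The constants $c,C$, and those hidden in $\lesssim$ and
$O(\cdot)$, depend only on them. We assume that $d\ge4$ and that $\eps$ is below
a small constant. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the
operator norm, $\Pi_W$ for the orthogonal projection onto $W$, and $\gamma$ for
the standard Gaussian measure or its density. For measures, $\|\cdot\|_1$ is the
$L^1$ norm of the density. Let $\sign(0)=1$ and
$\clip(t)=\max\{-1,\min\{1,t\}\}$. Until Section~\ref{sec:lower}, $x$ has law
$\mu\in\M$. Running times count arithmetic operations and oracle calls.

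\begin{definition}[Statistical algorithm]\label{def:sq}
A statistical algorithm of complexity $T$ adaptively submits at most $T$
functions $Q(x,y)\in[-1,1]$, whose second argument is the \emph{entire} label
function. For each it receives $\E_{x\sim\mu}Q(x,y)$ up to an adversarial error
$1/T$. It has no other access to the instance, and its computation is
unrestricted.
\end{definition}

A label query at $x_0$ is the case $Q(x,y)=y(x_0)$.

\subsection{Fourier transform and convolution}

We use $\widehat K(\xi)=\int K(t)e^{-i\xi\cdot t}\,dt$. In each dimension at most
$m$, fix a real radial Schwartz function $K$ with $\widehat K=1$ on
$\{|\xi|\le1\}$ and $\widehat K=0$ on $\{|\xi|\ge2\}$. For a subspace $U$ of
dimension at most $m$, define
\[
K_h(t)=h^{-\dim U}K(t/h),\qquad S_hf(x)=\int_Uf(x-t)K_h(t)\,dt .
\]
If $U=\{0\}$, then $S_h$ is the identity. We have $\int K_h=1$ and
$\int|t|^j|K_h(t)|\,dt\lesssim h^j$ for $0\le j\le3$. Since $\widehat{K_h}=1$ on
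the support of $\widehat{K_{2h}}$,
\begin{equation}\label{eq:repro}
S_{2h}S_h=S_{2h}.
\end{equation}
Bernstein's inequality for band-limited functions gives, for
$v_1,\dots,v_j\in U$,
\begin{equation}\label{eq:bern}
\|\partial_{v_1}\cdots\partial_{v_j}K_h\|_1\le
(2/h)^j|v_1|\cdots|v_j|\,\|K\|_1 .
\end{equation}

\section{Probability tools}\label{sec:tools}

We use the following standard facts; see \cite{bgl14} for background.

\begin{fact}[Moments]\label{f:mom}
If $\mu\in\M$ and $|u|=1$, then $(\E|u\cdot x|^k)^{1/k}\lesssim\sqrt k$ for all
$k\ge1$.
\end{fact}

\begin{fact}[Gaussian concentration]\label{f:conc}
If $\Phi$ is $L$-Lipschitz and $G\sim\gamma$, then
$\Pr[|\Phi(G)-\E\Phi(G)|>a]\le2e^{-a^2/(2L^2)}$.
\end{fact}

\begin{fact}[Ornstein--Uhlenbeck semigroup]\label{f:ou}
Let $P_tu(x)=\E u(e^{-t}x+\sqrt{1-e^{-2t}}\,G)$ with $G\sim\gamma$. This semigroup
is self-adjoint on $L^2(\gamma)$ and multiplies Hermite polynomials of degree
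$\ell$ by $e^{-\ell t}$. If $|u|\le1$, then $P_tu$ is smooth,
$|\nabla P_tu|\le t^{-1/2}$ and $\|\nabla^2P_tu\|\le t^{-1}$ everywhere. For a
halfspace $f$, $\E_\gamma|f-P_tf|\lesssim\sqrt t$.
\end{fact}

\section{Shifting, slicing and smoothing the marginal}\label{sec:marg}

Let $p=e^{-V}$ be the density of $\mu\in\M$. It has Gaussian tails and
$\nabla V$ grows at most linearly, so the integrations by parts below have no
boundary terms.

\begin{lemma}[Shifting]\label{l:shift}
If $|v|\le1$, then $\E|\phi(x+v)|\lesssim(\E\phi(x)^2)^{1/2}$ for every $\phi$.
\end{lemma}

\begin{proof}
We have $V(x)-2V(x-v)+V(x-2v)\le\kappa$. Hence
$p(x-v)^2/p(x)\le e^\kappa p(x-2v)$, whose integral is $e^\kappa$. Apply
Cauchy--Schwarz to $\int|\phi(x)|p(x-v)\,dx$.
\end{proof}

\begin{lemma}[Slicing]\label{l:slab}
For unit vectors $u,w$ and an interval $I$ of length $|I|$,
\[
\int_{w\cdot x\in I}\bigl(p+|\partial_u^2p|\bigr)\,dx\lesssim|I| .
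\]
\end{lemma}

\begin{proof}
Both $p$ and $|\partial_u^2p|$ are at most
$\omega=p\cdot((\partial_uV)^2+\kappa)$. On a line parallel to $w$, the maximum
of $\omega$ is at most the integral of $|\partial_w\omega|$. Therefore
\[
\int_{w\cdot x\in I}\omega\le|I|\int|\partial_w\omega|
\le|I|\cdot\E\bigl[|\partial_wV|((\partial_uV)^2+\kappa)
+2\kappa|\partial_uV|\bigr].
\]
For every unit $u$, integration by parts gives
$\E(\partial_uV)^2=\E\partial_u^2V\le\kappa$ and
$\E(\partial_uV)^4=3\E[(\partial_uV)^2\partial_u^2V]\le3\kappa^2$. So the last
expectation is $O(1)$.
\end{proof}

The square root in the next lemma is what makes the dimension decrease.

\begin{lemma}[Smoothing]\label{l:smooth}
Let $W$ have dimension $D$. Then
$\|\mu*N(0,s\Pi_W)-\mu\|_1\le\kappa s\sqrt D$.
\end{lemma}

\begin{proof}
Let $\Delta_W$ be the Laplacian along $W$. By the heat equation, the left side
is at most $\frac s2\|\Delta_Wp\|_1$. For a vector field $X$, put
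$X^*=X\cdot\nabla V-\dv X$. For $X=\Pi_W\nabla V$ we have $\Delta_Wp=p\,X^*$.

Suppose first that $X$ is any smooth field with bounded first and second
derivatives. Summing over repeated indices and integrating by parts twice,
\begin{align*}
\E(X^*)^2=\E[X_i\,\partial_iX^*]
&=\E\bigl[X_i(\partial_iX_j)\partial_jV+X_iX_j\partial_{ij}V
-X_i\partial_{ij}X_j\bigr]\\
&=\E\bigl[(\partial_jX_i)(\partial_iX_j)+X_iX_j\partial_{ij}V\bigr].
\end{align*}
By mollification and dominated convergence, the equality of the first and last
expressions extends to the $C^1$ Lipschitz field $X=\Pi_W\nabla V$. For this
field, the first term is $\tr((\Pi_W\nabla^2V\,\Pi_W)^2)\le\kappa^2D$. The
second has mean at most $\kappa\E|X|^2=\kappa\E\dv X\le\kappa^2D$. Thus
$\|\Delta_Wp\|_1=\E|X^*|\le\kappa\sqrt{2D}$.
\end{proof}

\section{Locate subspace}\label{sec:locate}

\subsection{Definitions and algorithm}

The procedure \textsc{LocateSubspace} receives query access to
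$r:\R^d\to[-1,1]$ and parameters $\zeta,\delta\in(0,1)$. Set
\[
J=\lceil\log_2\log_2d\rceil,\qquad\eta=\zeta^2/J^3,\qquad W_0=\R^d .
\]
For $j=0,\dots,J-1$ it performs the following steps.
\begin{enumerate}
\item Let $D_j=\dim W_j$ and $s_j=\eta/(\kappa\sqrt{D_j})$. Let
$G_j\sim N(0,s_j\Pi_{W_j})$ be independent of $x,G_0,\dots,G_{j-1}$. Define
\[
z_j(x)=\E_{G_0,\dots,G_j}r(x+G_0+\dots+G_j),\qquad
M_j=\E\bigl[\nabla_{W_j}z_j(x)\,\nabla_{W_j}z_j(x)^\top\bigr],
\]
where $\nabla_{W_j}$ is the gradient along $W_j$.
\item Compute a symmetric estimate $\widehat M_j$ on $W_j$ with
$\|\widehat M_j-M_j\|\le\eta^2/2$.
\item Let $W_{j+1}\subseteq W_j$ be spanned by the eigenvectors of
$\widehat M_j$ with eigenvalue at least $\eta^2$.
\end{enumerate}
The output is $W=W_J$. If some $W_j$ is $\{0\}$, we stop and take all remaining
subspaces and noise vectors to be zero. Write $G=G_0+\dots+G_{J-1}$ and
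$z(x)=\E_Gr(x+G)$.

\subsection{Sample complexity and running time}

\begin{lemma}\label{l:time}
With $\poly(d/(\zeta\delta))$ samples, queries and time, all estimates in Step 2
are correct with probability at least $1-\delta$. Also $\tr M_j\le1/s_j$.
\end{lemma}

\begin{proof}
Differentiating the Gaussian density gives
\[
\nabla_{W_j}z_j(x)=s_j^{-1}\E_{G_0,\dots,G_j}[r(x+G_0+\dots+G_j)\,G_j].
\]
The inner product of this vector with any unit vector is at most $s_j^{-1/2}$,
which bounds the trace. Now draw one $x$ and two independent copies of the
noise. The outer product of the two resulting one-query gradient estimates is an
unbiased estimate of $M_j$. Its squared Frobenius norm has mean at most
$D_j^2/s_j^2$. Average independent copies, symmetrize, and apply Chebyshev's
inequality.
\end{proof}

\subsection{Performance guarantees}

\begin{lemma}[Guarantees of \textsc{LocateSubspace}]\label{l:locate}
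If all estimates are correct, the following hold.
\begin{description}
\item[Property I:] $\dim W\lesssim J^{18}\zeta^{-12}$.
\item[Property II:] $G$ has covariance at most $\zeta^2I$, and the law of $x+G$
is within $\zeta$ of $\mu$ in $\|\cdot\|_1$.
\item[Property III:] $\E|z(x+v)-z(x)|\lesssim\zeta$ for all $v\in W^\perp$ with
$|v|\le1$.
\end{description}
\end{lemma}

\begin{proof}
\emph{Property I.} The matrix $M_j$ has at least $D_{j+1}$ eigenvalues of size at
least $\eta^2/2$. So $D_{j+1}\le2/(\eta^2s_j)=A\sqrt{D_j}$, where
$A=2\kappa/\eta^3$. By induction $D_j\le A^2d^{2^{-j}}$, and hence
$D_J\le2A^2$.

\emph{Property II.} We have $\sum_js_j\le J\eta\le\zeta^2$. By
Lemma~\ref{l:smooth}, adding a single $G_j$ moves $\mu$ by at most $\eta$.
Convolution contracts $\|\cdot\|_1$, so adding any subset of the $G_j$ moves
$\mu$ by at most $J\eta\le\zeta$.

\emph{Property III.} Write $v=\sum_{j<J}v_j$ with
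$v_j\in W_j\cap W_{j+1}^\perp$. These vectors are orthogonal, so they and their
partial sums have norm at most $1$. By Step 3, $v_j^\top M_jv_j\le2\eta^2$.
Lemma~\ref{l:shift} then gives
\[
\E|z_j(x+v_j)-z_j(x)|\le\int_0^1\E|\partial_{v_j}z_j(x+av_j)|\,da
\lesssim\eta .
\]
The function $z$ is the average of $z_j$ over the later noise vectors, which move
$\mu$ by at most $J\eta$. Hence $\phi_j(x)=z(x+v_j)-z(x)$ satisfies
$\E|\phi_j|\lesssim J\eta$. Since $|\phi_j|\le2$, also
$\E\phi_j^2\lesssim J\eta$. Telescoping and using Lemma~\ref{l:shift} again,
\[
\E|z(x+v)-z(x)|\le\sum_{j<J}\E|\phi_j(x+v_0+\dots+v_{j-1})|
\lesssim J\sqrt{J\eta}=\zeta .\qedhere
\]
\end{proof}

\section{Weak learning}\label{sec:weak}

In this section $r$, $W$, $G$ and $z$ are as in Lemma~\ref{l:locate}.

\subsection{Error due to filtering}

\begin{lemma}[Cubic error]\label{l:cubic}
Let $f\in\mathcal C_m$, let $U\subseteq W^\perp$ have dimension at most $m$, and
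let $0<h\le1$. Then
\[
|\E[r\cdot(f-S_hf)]|\lesssim h^3+\zeta .
\]
\end{lemma}

\begin{proof}
Assume $U\ne\{0\}$ and put $g=f-S_hf$, so that $|g|\lesssim1$. Let $w_i$ be the
unit normals of the halfspaces defining $f$. For any vector $v$, the set
$\{x:f(x+v)\ne f(x)\}$ lies in a union of at most $m$ slabs, of widths
$|w_i\cdot v|$. The same holds for translates of $f$. Since
$g(x)=\int(f(x)-f(x-t))K_h(t)\,dt$, Lemma~\ref{l:slab} gives, for every $v$ and
every unit $u$,
\begin{equation}\label{eq:g}
\E|g(x+v)-g(x)|\lesssim\sum_i|w_i\cdot v|,\qquad
\int|g(x)|\,|\partial_u^2p(x+v)|\,dx\lesssim h .
\end{equation}

\emph{Replacing $r$ by $z$.} We have $\E[zg]=\E[r(x+G)g(x)]$. By \eqref{eq:g} and
the covariance bound in Property II, this is within $O(\zeta)$ of
$\E[r(x+G)g(x+G)]$. By the second part of Property II, the latter is within
$O(\zeta)$ of $\E[rg]$. It remains to bound $\E[zg]$.

\emph{Moving the filter onto $zp$.} Write
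$\Delta_t^2\phi(x)=\phi(x+t)-2\phi(x)+\phi(x-t)$. By \eqref{eq:repro},
$S_{2h}g=0$. The kernel $K_{2h}$ is even and has integral $1$, so
\begin{equation}\label{eq:move}
\E[zg]=\int g\cdot\bigl(zp-S_{2h}(zp)\bigr)\,dx
=-\frac12\int_UK_{2h}(t)\int g\cdot\Delta_t^2(zp)\,dx\,dt .
\end{equation}
We split the second difference as
\[
\Delta_t^2(zp)(x)=z(x)\,\Delta_t^2p(x)
+\sum_{\pm}\bigl(z(x\pm t)-z(x)\bigr)\,p(x\pm t).
\]
The sum over $\pm$ has $L^1$ norm at most $\sum_\pm\E|z(x)-z(x\mp t)|$. This is
$O(\zeta)$ for $|t|\le1$ by Property III, and is always at most $4$. So it is
$O(\zeta+|t|^3)$ for all $t\in U$.

For the other term, let $u=t/|t|$. Then
\[
\Delta_t^2p(x)=|t|^2\int_{-1}^1(1-|a|)\,\partial_u^2p(x+at)\,da,
\]
and \eqref{eq:g} gives $\int|g\,z\,\Delta_t^2p|\,dx\lesssim h|t|^2$. Substituting
into \eqref{eq:move},
\[
|\E[zg]|\lesssim\int_U|K_{2h}(t)|\,\bigl(h|t|^2+|t|^3+\zeta\bigr)\,dt
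\lesssim h^3+\zeta .\qedhere
\]
\end{proof}

\subsection{The dictionary}

Choose a small constant $c_0$ and then a large constant $C_0$, and set
\[
\zeta=c_0\eps,\qquad h=c_0\eps^{1/3},\qquad k=\lceil C_0h^{-2}\rceil
=O(\eps^{-2/3}).
\]
Let $\mathcal N$ be a $\zeta^2$-net of the unit sphere of $W$. Normalizing the
points of a grid gives one of size $((1+\dim W)/\eps)^{O(\dim W)}$.

\begin{lemma}[Weak learning]\label{l:weak}
There is $\beta=(d/\eps)^{-O(k)}$, with $\beta\le\eps/3$, for which the following
holds. From $W$ one can construct, in time $d^{O(k)}2^{\poly(1/\eps)}$, a set
$\mathcal D$ of explicit functions $\R^d\to[-1,1]$ such that, if
$|\E[rf]|\ge\eps$ for some $f\in\mathcal C_m$, then $\E[r\chi]\ge3\beta$ for
some $\chi\in\mathcal D$.
\end{lemma}

\begin{proof}
\emph{Rounding the normals.} Move each unit normal $w_i$ of $f$ by at most
$\zeta^2$, so that $\Pi_Ww_i$ becomes zero or a multiple of a point of
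$\mathcal N$. By Fact~\ref{f:mom}, this changes $w_i\cdot x$ by more than $\zeta$
with probability $O(\zeta^2)$. By Lemma~\ref{l:slab}, $f$ therefore changes with
probability $O(\zeta)$. We keep the name $f$ for the new function.

Let $U$ be the span of the vectors $\Pi_{W^\perp}w_i$. For small $c_0$,
Lemma~\ref{l:cubic} gives $|\E[r\cdot S_hf]|\ge\eps/2$.

\emph{Taylor expansion.} Suppose that $U\ne\{0\}$. Since
$f(x)=f(\Pi_Wx+\Pi_Ux)$,
\[
S_hf(x)=\int_Uf(\Pi_Wx+t)\,K_h(\Pi_Ux-t)\,dt .
\]
Expand in $\Pi_Ux$ about $0$ up to degree $k-1$. By \eqref{eq:bern} the remainder
is at most $\|K\|_1(2|\Pi_Ux|/h)^k/k!$. By Fact~\ref{f:mom} its mean is at most
$(C/(h\sqrt k))^k\le2^{-k}\le\eps/4$. The Taylor polynomial is
\[
\sum_{j<k}\frac1{j!}\int_Uf(\Pi_Wx+t)\,
\Bigl[\Bigl(\sum_{i=1}^dx_i\,\partial_{\Pi_Ue_i}\Bigr)^jK_h\Bigr](-t)\,dt .
\]
By \eqref{eq:bern}, it is a signed mixture of functions $f(\Pi_Wx+t)\,x^\alpha$,
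with monomials $x^\alpha$ of degree less than $k$, of total weight at most
$Ck(2d/h)^k$. So for some $t$ and $\alpha$,
\[
|\E[r(x)\,f(\Pi_Wx+t)\,x^\alpha]|\ge\beta_0:=\frac{\eps}{8Ck(2d/h)^k}.
\]
If $U=\{0\}$, this holds with $t=0$ and $\alpha=0$. In both cases
$x\mapsto f(\Pi_Wx+t)$ belongs to $\mathcal C_m$ and has its normals in
$\mathcal N$.

\emph{Clipping and rounding the thresholds.} H\"older's inequality and
Fact~\ref{f:mom} give $\E(x^\alpha)^2\le(Ck)^k$. Set $B=2(Ck)^k/\beta_0$ and
$\beta=\beta_0/(8B)$. We have
$|x^\alpha-B\clip(x^\alpha/B)|\le(x^\alpha)^2/B$. Hence replacing $x^\alpha$ by
$\clip(x^\alpha/B)$ leaves a correlation of absolute value at least
$\beta_0/(2B)=4\beta$.

Take a grid of mesh $c\beta$ in $[-1/(c\beta),1/(c\beta)]$, and move each
threshold to its nearest grid point. By Lemma~\ref{l:slab} and Markov's
inequality, this costs at most $\beta$ if $c$ is small.

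We therefore let $\mathcal D$ consist of all functions
$\pm f_0(x)\clip(x^\alpha/B)$, where $x^\alpha$ has degree less than $k$ and
$f_0\in\mathcal C_m$ has normals in $\mathcal N$ and thresholds in the grid. Its
size is at most $(1+|\mathcal N|)^m(d/\eps)^{O(k)}$. By Property I,
\[
\log(1+|\mathcal N|)\lesssim J^{19}\eps^{-13}\le J^{38}+\eps^{-26}.
\]
Since $J^{38}\lesssim\log d$, the size is $d^{O(k)}2^{\poly(1/\eps)}$.
\end{proof}

\section{Converting weak learning into agnostic learning}\label{sec:boost}

We use boosting by relabeling \cite{kk09,fel10}, with the calibration test of
\cite{ghkrw23}. It changes the labels and keeps the marginal, so
Lemma~\ref{l:weak} applies in every round.

\subsection{Algorithm}

The procedure \textsc{Learn} starts with the predictor $q=0$ and repeats the
following steps.
\begin{enumerate}
\item Put $r=(y-q)/2$. Run \textsc{LocateSubspace} on $r$, and build
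$\mathcal D$.
\item Estimate $\E[r\chi]$ to within $\beta$ for every
$\chi\in\mathcal D\cup\{\pm\sign q\}$.
\item If some estimate is at least $2\beta$, replace $q$ by
$\clip(q+2\beta\chi)$ for that $\chi$. Otherwise return $H=\sign q$.
\end{enumerate}

\subsection{Main result}

\begin{theorem}[Formal version of Theorem~\ref{thm:i1}]\label{thm:upper}
For every $\mu\in\M$ and every $y$, with probability at least $0.9$,
\textsc{Learn} returns $H$ satisfying \eqref{eq:goal} for $\mathcal C_m$ with
excess error $2\eps$. Its samples, queries and running time are at most
$d^{O(\eps^{-2/3})}+2^{\poly(1/\eps)}$. It can be implemented as a statistical
algorithm of the same complexity.
\end{theorem}

\begin{proof}
Suppose that all estimates are correct. An update uses $\chi$ with
$\E[(y-q)\chi]\ge2\beta$, and clipping only moves a value closer to $y$. So the
update decreases $\E(y-q)^2$ by at least $8\beta^2-4\beta^2$. This quantity
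starts at $1$, so there are at most $\beta^{-2}$ rounds. We cap the number of
rounds accordingly and allow each a failure probability $\beta^2/10$.

We store $q$ as its list of updates, so it can be evaluated in time
$\poly(d/\beta)$ without queries. By Lemmas~\ref{l:time} and~\ref{l:weak}, the
total cost is $d^{O(k)}2^{\poly(1/\eps)}$. The inequality $ab\le a^2+b^2$ gives
the stated form. The algorithm needs only the entries of $s_jM_j$ and the numbers
$\E[r\chi]$. All are expectations of the kind allowed in
Definition~\ref{def:sq}.

At termination $|\E[r\sign q]|<3\beta\le\eps$. By Lemma~\ref{l:weak}, also
$|\E[rf]|<\eps$ for every $f\in\mathcal C_m$. Therefore
\[
\E[yf]\le\E[qf]+2\eps\le\E[q\sign q]+2\eps\le\E[yH]+4\eps .
\]
The claim follows since $\Pr[f\ne y]=(1-\E[yf])/2$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

We now work on $\R^{2d}$, with points $(x,x')\in\R^d\times\R^d$. The label will
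depend only on $x'$, and the good halfspace only on $x$. Throughout,
$d^{-1/2}\le\eps\le\eps_0$ for a small constant $\eps_0$, so $d$ is large.
Expectations without a subscript are over $\gamma$. Let
$n=\lfloor\sqrt d\rfloor$.

\subsection{Construction of the label function}

Let $1\le\ell\le n$ and $N=n^\ell$. Take disjoint blocks
$x'_1,\dots,x'_\ell\in\R^n$ of the coordinates of $x'$. For a tensor $\Gamma$
with independent standard Gaussian entries, put
\[
\psi(x')=N^{-1/2}\sum_{i_1,\dots,i_\ell=1}^n\Gamma_{i_1\dots i_\ell}\,
x'_{1,i_1}\cdots x'_{\ell,i_\ell},\qquad\sigma=\sign\psi .
\]

\begin{lemma}[Stable and unpredictable labels]\label{l:mask}
Let $\mathcal H$ be a fixed set of functions $\R^d\to[-1,1]$ with
$\ln|\mathcal H|\le\eps^4N/2-6$. With probability at least $0.95$ over $\Gamma$:
\begin{description}
\item[Property I:] $|\E[\sigma H]|\le C_1\eps$ for all $H\in\mathcal H$, where
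$C_1=601$.
\item[Property II:] $\E[\sigma\cdot P_t\sigma]\ge c$ for all $0<t\le1/\ell$.
\end{description}
\end{lemma}

\begin{proof}
Given $x'$, the value $\psi(x')$ is a centered Gaussian with variance
$v=\prod_j(|x'_j|^2/n)$. Since $\E|x'_j|^{-2}=1/(n-2)$, we have
$\E v^{-1/2}\le(n/(n-2))^{\ell/2}\le e^2$. Hence
$\Pr_{\Gamma,x'}[|\psi|\le a]\le6a$. By Markov's inequality, for each fixed $a$,
with probability at least $0.99$ over $\Gamma$,
\begin{equation}\label{eq:small}
\Pr_{x'}[|\psi|\le a]\le600a .
\end{equation}

The monomials of $\psi$ are orthonormal. So the map
$\Gamma\mapsto\E[H\clip(\psi/\eps)]$ is Lipschitz with constant
$1/(\eps\sqrt N)$. It is odd, so its mean is zero. By Fact~\ref{f:conc}, it is at
most $\eps$ in absolute value for all $H\in\mathcal H$, except with probability
$2|\mathcal H|e^{-\eps^4N/2}\le0.01$. Together with \eqref{eq:small} for
$a=\eps$, this gives Property I.

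Taking $a=1/1200$ in \eqref{eq:small} gives $\E|\psi|\ge1/2400$. Also
$\E\psi^2\le100$ with probability at least $0.99$. Since
$P_{t/2}\psi=e^{-\ell t/2}\psi$, Cauchy--Schwarz gives
\[
\E[\sigma P_t\sigma]=\E(P_{t/2}\sigma)^2
\ge\frac{(\E[\sigma P_{t/2}\psi])^2}{\E\psi^2}
=e^{-\ell t}\,\frac{(\E|\psi|)^2}{\E\psi^2}\ge c .\qedhere
\]
\end{proof}

\subsection{Construction of the marginal}

\begin{lemma}[Planting]\label{l:plant}
Let $0<t\le1$. Let $g:\R^d\to[-1,1]$ be $C^2$, with $|\nabla g|\lesssim t^{-1/2}$
and $\|\nabla^2g\|\lesssim t^{-1}$. Put $\delta=ct$ for a small constant $c$. Then
the probability density
\[
\mu_g(x,x')=Z^{-1}\gamma(x)\gamma(x')\bigl(1+\delta\,g(x)\,P_t\sigma(x')\bigr)
\]
belongs to $\M$, and $Z\in[1/2,3/2]$. For every bounded function $f$ of $x$,
\begin{equation}\label{eq:plant}
Z\cdot\E_{\mu_g}[\sigma f]=\E\sigma\cdot\E f
+\delta\,\E[\sigma P_t\sigma]\cdot\E[gf].
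\end{equation}
\end{lemma}

\begin{proof}
Let $R(x,x')=g(x)P_t\sigma(x')$. By Fact~\ref{f:ou}, $|R|\le1$,
$|\nabla R|\lesssim t^{-1/2}$ and $\|\nabla^2R\|\lesssim t^{-1}$. For
$\delta\le1/2$ it follows that $\|\nabla^2\ln(1+\delta R)\|\lesssim\delta/t$. This
is at most $1-1/\kappa$ when $c$ is small, which gives the Hessian bounds. We
have $|Z-1|\le\delta$, and the mean has norm at most $\delta/Z\le1$.
Identity \eqref{eq:plant} holds because $x$ and $x'$ are independent under
$\gamma$.
\end{proof}

\begin{lemma}[Hidden oscillation]\label{l:osc}
For every even $k\ge2$ there is a smooth $g:\R\to[-1,1]$, with
$|g'|\lesssim\sqrt k$ and $|g''|\lesssim k$, that is orthogonal in $L^2(\gamma)$
to all polynomials of degree less than $k$, and satisfies
$\E[gf]\ge ck^{-1/2}$ for some halfspace $f$ on $\R$.
\end{lemma}

\begin{proof}
Let $\theta$ be a fixed smooth function supported in $(-1/2,1/2)$ with integral
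$1$. Put $a_j=(j-k/2)/\sqrt k$, and define $g_0$ by
\[
g_0(a)\gamma(a)=\sqrt k\,2^{-k}\sum_{j=0}^k(-1)^j\binom kj\,
\theta\bigl(\sqrt k\,(a-a_j)\bigr).
\]
A $k$-th finite difference annihilates polynomials of degree less than $k$, which
gives the orthogonality.

The summands have disjoint supports. For $0\le i\le k/2$,
\[
\binom k{k/2+i}\Big/\binom k{k/2}
=\prod_{l=1}^i\Bigl(1-\frac{2l-1}{k/2+l}\Bigr)\le e^{-i^2/k},
\]
so $\sqrt k\,2^{-k}\binom kj\le e^{-a_j^2}$. On the $j$-th support we have
$|a|\le\sqrt k$ and $1/\gamma(a)\lesssim e^{a_j^2/2}$. Hence
$|g_0^{(l)}|\lesssim k^{l/2}$ for $l=0,1,2$.

Finally, $\sum_{j\le k/2}(-1)^j\binom kj=\pm\binom{k-1}{k/2}$. So the integral of
$g_0\gamma$ over $a<1/(2\sqrt k)$ has absolute value
$2^{-k}\binom{k-1}{k/2}\ge ck^{-1/2}$, while its total integral is zero. Take
$g=g_0/C$.
\end{proof}

\subsection{Statistical algorithms}

We combine these constructions with the hidden-direction argument of
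\cite{dks17}.

\begin{theorem}[Formal version of Theorem~\ref{thm:i2}]\label{thm:sq}
For $d^{-1/2}\le\eps\le\eps_0$, every statistical algorithm that learns
halfspaces on $\R^{2d}$ under $\M$ to excess error $\eps$ has complexity at least
$d^{c\eps^{-2/3}}$.
\end{theorem}

\begin{proof}
Let $k$ be the largest even integer at most $c_1\eps^{-2/3}$, where $c_1\le1$ is
a small constant chosen below. Taking $\eps_0$ small, we have
$20\le k\le d^{1/3}$. Consider an algorithm of complexity
$T=\lfloor d^{k/20}\rfloor$, and fix its random bits. Note that $T\ge1/\eps$.

\emph{The instance.} Take $\ell=k$, $t=1/k$, and $g$ from Lemma~\ref{l:osc}. For
a uniform unit vector $w\in\R^d$, let $g_w(x)=g(w\cdot x)$. The label is
$\sigma(x')$ and the marginal is $\mu_w=\mu_{g_w}$. Here $Z=1$, since
$\E g_w=0$.

Consider the run in which each query is answered by its mean under $\gamma$,
rounded to the nearest multiple of $1/T$. This run depends on $\sigma$ but not
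on $w$. Let $H$ be its output.

\emph{The output does not predict $\sigma$.} The run has at most $(2T+1)^T$
possible outputs. Let $\mathcal H$ consist of their averages over $x\sim\gamma$,
together with the constant $1$. Since $\eps^4N\ge d^{0.4k-2}\ge T^3$,
Lemma~\ref{l:mask} applies. With probability at least $0.95$, its Property II
holds and
\[
|\E[\sigma H]|\le C_1\eps,\qquad|\E\sigma|\le C_1\eps .
\]
Fix such a $\sigma$.

\emph{The answers are valid for most $w$.} The Hermite expansion of $g$ has no
terms of degree below $k$, so $|\E[g_wg_{w'}]|\le|w\cdot w'|^k$. The operator
$\E_w[g_w\otimes g_w]$ on $L^2(\gamma)$ thus has squared Hilbert--Schmidt norm
at most $\E_{w,w'}(w\cdot w')^{2k}\le(2k/d)^k\le d^{-k/2}$. So, for every
function $\phi$ of $x$ with $|\phi|\le1$,
\[
\E_w\bigl(\E[\phi g_w]\bigr)^2\le d^{-k/4}.
\]
For a query $Q$, we have $\E_{\mu_w}Q-\E Q=\delta\,\E[\phi g_w]$ with
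$\phi(x)=\E_{x'\sim\gamma}[Q\cdot P_t\sigma]$. Apply this to the $T$ queries of
the run and to $Q=\sigma H$. By Markov's inequality, all these differences are at
most $1/(2T)$ in absolute value, except with probability
$4T^2(T+1)d^{-k/4}\le0.01$. In that case the run is legal for $\mu_w$, and
\[
\E_{\mu_w}[\sigma H]\le(C_1+1)\eps .
\]

\emph{A halfspace does better.} By \eqref{eq:plant}, Property II and
Lemma~\ref{l:osc}, some halfspace $f$ with normal $\pm w$ has
\[
\E_{\mu_w}[\sigma f]\ge ck^{-3/2}-C_1\eps\ge(C_1+4)\eps,
\]
if $c_1$ is small. So $H$ has excess error at least $3\eps/2$.

Let the oracle give the rounded Gaussian answer whenever it is legal, and the
exact answer otherwise. Averaging over the random bits, there is an instance on
which the algorithm succeeds with probability at most $0.06$.
\end{proof}

\subsection{General algorithms}

In the problem \textsc{Detect}$(d,\rho)$ one receives independent examples
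$(X,Y)\in\R^d\times\{\pm1\}$ with $X\sim\gamma$, and no queries. One must
distinguish, with probability at least $2/3$, between two cases. In the null
case $Y$ is uniform and independent of $X$. In the planted case
$\E[Yf(X)]\ge\rho$ for some halfspace $f$.

As usual, a learner with running time $T$ outputs a hypothesis that is described
by at most $T$ bits and can be evaluated in time $\poly(T,d)$.

\begin{theorem}[Removing the queries]\label{thm:red}
Let $d^{-1/2}\le\eps\le\eps_0$. Suppose that a query algorithm learns halfspaces
on $\R^{2d}$ under $\M$ to excess error $\eps$ in time
$T\le d^{\eps^{-2/3}/10}$. Then \textsc{Detect}$(d,C_2\eps^{1/3})$ can be solved
in time $\poly(T,d)$, where $C_2$ is a constant.
\end{theorem}

\begin{proof}
Let $t=\eps^{2/3}$, and let $\ell$ be the least integer with
$n^\ell\ge20T/\eps^4$. Then $\ell\le1/t\le n$ and $N=\poly(T,d)$. Draw $\Gamma$
explicitly, and answer all label queries by $\sigma(x')$. Apply
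Lemma~\ref{l:mask} to the constant $1$ and to the averages over $x\sim\gamma$ of
all hypotheses of at most $T$ bits. Assume that its conclusions hold.

To produce a sample, take an example $(X,Y)$ and independent
$x',G,G'\sim\gamma$. Put
\[
x=e^{-t}X+\sqrt{1-e^{-2t}}\,G,\qquad x''=e^{-t}x'+\sqrt{1-e^{-2t}}\,G' .
\]
Accept $(x,x')$ with probability $(1+\delta Y\sigma(x''))/2$, and repeat on
rejection. Let $u(X)=\E[Y\mid X]$ and $g=P_tu$. Then $\E[Y\mid x]=g(x)$, so the
accepted points have law $\mu_g$. By Fact~\ref{f:ou} and Lemma~\ref{l:plant},
$\mu_g\in\M$. Run the learner to obtain $H$. Then estimate
$\E_{\mu_g}[\sigma H]$ to within $\eps/2$, with confidence $0.99$, from fresh
samples.

In the null case $g=0$ and $\mu_g=\gamma$. By Property I this correlation is at
most $C_1\eps$.

In the planted case $\E[gf]=\E[u\,P_tf]\ge(C_2-C)\eps^{1/3}$. Recall that
$\delta=c\eps^{2/3}$. For large $C_2$, identity \eqref{eq:plant} and
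Lemma~\ref{l:mask} give $\E_{\mu_g}[\sigma f]\ge(C_1+4)\eps$. So, when the learner
succeeds, $\E_{\mu_g}[\sigma H]\ge(C_1+2)\eps$.

Comparing the estimate with $(C_1+1)\eps$ is correct with probability at least
$0.84$.
\end{proof}

\begin{fact}[\cite{dkr23}]\label{f:dkr}
Assume the subexponential hardness of LWE, as formulated in \cite{dkr23}. For
every constant $b\in(0,1)$ and every integer $k$ with $\log d\le k\le cd$,
\textsc{Detect}$(d,c/\sqrt{k\log d})$ cannot be solved in time $d^{O(k^b)}$.
\end{fact}

\begin{corollary}[Formal version of Theorem~\ref{thm:i3}]\label{cor:lwe}
Under the same assumption, for every $\alpha\in(0,2/3)$ there is $C_\alpha$ with
the following property. For $d^{-1/2}\le\eps\le(\log d)^{-C_\alpha}$, no query
algorithm learns halfspaces on $\R^{2d}$ under $\M$ to excess error $\eps$ in
time $d^{\eps^{-\alpha}}$.
\end{corollary}

\begin{proof}
Choose $b\in(3\alpha/2,1)$ and $k=\lfloor c'\eps^{-2/3}/\log d\rfloor$. For small
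$c'$, the correlation in Fact~\ref{f:dkr} is at least $C_2\eps^{1/3}$. For large
$C_\alpha$ and $d$, we have $\log d\le k\le d^{1/3}$ and
$\eps^{-\alpha}\le\min\{k^b,\eps^{-2/3}/10\}$. Such a learner would therefore
contradict Fact~\ref{f:dkr}, by Theorem~\ref{thm:red}.
\end{proof}

\section{Conclusion and future directions}\label{sec:end}

Under an unknown well-conditioned marginal, queries lower the exponent of
agnostic halfspace learning from $\eps^{-2}$ to $\eps^{-2/3}$, and statistical
algorithms cannot lower it further. Three questions remain.

\paragraph{Nonsmooth marginals.}
Our algorithm uses convexity only for its tail bounds, but it uses the bound on
the Hessian throughout. We do not know whether queries lower the exponent for
the uniform distribution on an unknown convex body.

\paragraph{Very small error.}
The term $2^{\poly(1/\eps)}$ comes from the exhaustive search in $W$. Reducing
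it to $2^{\widetilde O(\eps^{-2/3})}$ would make Corollary~\ref{cor:lwe} tight as
well.

\paragraph{Proper learning.}
Our hypothesis is not a halfspace. It is open whether a halfspace of nearly
optimal error can be found in the same time.

\end{document}
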